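\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Csp}{CSP}
\DeclareMathOperator{\mi}{mi}
\DeclareMathOperator{\mx}{mx}
\DeclareMathOperator{\pp}{pp}
\DeclareMathOperator{\lele}{ll}
\newcommand{\Q}{\mathbb Q}
\newcommand{\LL}{\mathbb L}
\newcommand{\bA}{\mathfrak A}
\newcommand{\bB}{\mathfrak B}
\newcommand{\bD}{\mathfrak D}
\newcommand{\cC}{\mathscr C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\F}{\mathbf F}

\title{The Tractability Conjecture for Algebraic Products of Orders, Trees,\\ and Structures without the Strict Order Property}
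\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the infinite-domain tractability conjecture for the first-order expansions of a large class of algebraic products. There may be any finite number of factors, and they may be of different kinds. A factor can be the order of the rationals, the homogeneous binary branching $C$-relation, the random partial order, or any finitely bounded homogeneous model-complete core that has an $\omega$-categorical Ramsey expansion and does not have the strict order property. Constraints may have any arity and may link the factors in any first-order definable way. One algorithm solves all tractable cases: it adds counters to the instance and passes to a tractable finite-domain CSP whose values are formal terms in local solutions. Correctness is proved one factor at a time, by constructions on solutions of this finite CSP and by an absorption theorem for orbits. The result extends the classification of Bodirsky, Jonsson, Martin, Mottet, and Semani\v{s}inov\'a for the powers of $(\Q;<)$, and solves their problem about the powers of the random partial order.
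\end{abstract}

\noindent\textbf{Key words.} constraint satisfaction, algebraic products, polymorphisms, strict order property, Ramsey theory, polynomial-time tractability

\smallskip
\noindent\textbf{MSC codes.} 68Q25, 08A70, 03C35

\section{Introduction}

We first recall the setting, then state what we prove, and finally describe the organisation of the article.

\subsection*{Background}

Let $\bB$ be a structure with a finite relational signature. The constraint satisfaction problem $\Csp(\bB)$ asks whether a given finite structure maps homomorphically to $\bB$. For finite $\bB$, Bulatov~\cite{Bul} and Zhuk~\cite{Zhuk} proved that the problem is in P unless $\bB$ has a primitive positive construction of the triangle $K_3$, in which case it is NP-complete. Problems from temporal, spatial, and phylogenetic reasoning need infinite templates. The \emph{tractability conjecture} of Bodirsky and Pinsker predicts the same dichotomy for all first-order reducts of finitely bounded homogeneous structures~\cite{BPP,wonderland}.

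Most confirmations treat a single base structure, such as $(\Q;<)$~\cite{BKara}, the binary branching $C$-relation~\cite{BJP}, or the random partial order~\cite{KVP}. Two methods reach further. The first replaces tuples by their orbits and so obtains a finite-domain CSP~\cite{BM,MP}. It needs canonical polymorphisms. These are missing for many tractable temporal templates, and even for some templates without the strict order property~\cite{MNP,Pin}.

The second method is due to Bodirsky, Jonsson, Martin, Mottet, and Semani\v{s}inov\'a~\cite{Products}. They classified the first-order expansions of the algebraic powers of $(\Q;<)$ and transferred the result to several calculi from qualitative reasoning. Their proof rests on normal forms for temporal relations. They propose to study products of other structures, and name the powers of the random partial order as an open case. They also suggest attacking the conjecture along the dividing lines of model theory. Bodirsky and Grzywaczyk~\cite{BG} have since used their normal forms for templates built from finitely many disjoint copies of $(\Q;<)$. Outside the scope of the conjecture, dividing lines alone are known not to be enough: there are stable $\omega$-categorical structures with an undecidable CSP~\cite{BBHS}.

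\subsection*{Contributions}

\begin{definition}
A structure is \emph{admissible} if it is one of the following.
\begin{enumerate}
\item The order $(\Q;<)$.
\item The homogeneous binary branching $C$-relation $(\LL;C)$.
\item The random partial order $(\mathbb P;<,\perp)$, where $\perp$ denotes incomparability.
\item A finitely bounded homogeneous model-complete core that has an $\omega$-categorical Ramsey expansion and does not have the strict order property.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:main}
Let $\bA_1,\dots,\bA_n$ be admissible, and let $\bB$ be a first-order expansion of $\bA_1\boxtimes\dots\boxtimes\bA_n$ with a finite signature. Then exactly one of the following holds.
\begin{itemize}
\item $\bB$ has a primitive positive construction of $K_3$, and $\Csp(\bB)$ is NP-complete.
\item $\bB$ has no such construction, and $\Csp(\bB)$ is in P.
\end{itemize}
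\end{theorem}

The complexity dichotomy of~\cite{Products} is the case where all factors are $(\Q;<)$. The factors of the fourth kind are described by model-theoretic properties alone, and we use no classification of them. They include all finite cores with their orbits, the generic graphs and hypergraphs, and many structures with metrics or equivalence relations; see Section~\ref{sect:class}.

The difficulty with products is that the factors interact. A system of linear equations in one factor can force equalities in a second, and these can change which linear orders are possible in a third. We therefore do not run separate algorithms for the factors. We solve a single finite-domain CSP, and call its solutions \emph{pseudo-solutions}. A pseudo-solution behaves like a finite set of solutions that can only be inspected on a bounded number of variables at a time. One can fix its values on a few variables, apply polymorphisms to it, and remove its ambiguity along any finite quotient with a cyclic operation. We use these constructions to make a pseudo-solution unambiguous on one factor after another, and at the end it is a solution. For orders and trees the counters supply a least element or a root. For factors without the strict order property we prove an absorption theorem for orbits.

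Several ingredients come from earlier work. Relaxations over free algebras follow the free structures of~\cite{BBKO}, and relaxations on tuples of variables are studied in~\cite{BHZ}. The counters are a form of sampling~\cite{BMT}. Certificates of local consistency are combined by polymorphisms in~\cite{BG}. The recursions in Section~\ref{sect:split} follow the algorithms in~\cite{BKara,BJP}, and the way we separate two factors adapts the domination argument of~\cite{Products}. The proof of Proposition~\ref{prop:absorption} starts like the finite absorption theorem~\cite{BK}, with essential relations as in~\cite{BKazda} and central relations as in~\cite{Zhuk}. We use the finite-domain dichotomy as a black box.

The tractability conjecture itself remains open. Like~\cite{Products}, we treat expansions of products and not arbitrary first-order reducts.

\subsection*{Outline}

Section~\ref{sect:prelim} fixes notation and lists the results that we quote. Section~\ref{sect:pseudo} presents the algorithm and the constructions on pseudo-solutions. Section~\ref{sect:split} treats orders and trees. Section~\ref{sect:nsop} contains the algebra for factors without the strict order property, and Section~\ref{sect:reduce} applies it. Section~\ref{sect:class} proves Theorem~\ref{thm:main} and gives applications. Section~\ref{sect:conc} lists open problems.

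\section{Preliminaries}\label{sect:prelim}

All structures are countable. We refer to~\cite{Book} for standard facts about $\omega$-categorical structures and their polymorphisms.

\subsection{Basic Definitions}

A relational structure is \emph{homogeneous} if isomorphisms between its finite substructures extend to automorphisms. It is \emph{finitely bounded} if its signature is finite and its finite substructures are described by finitely many forbidden substructures, the \emph{bounds}. An $\omega$-categorical structure is a \emph{model-complete core} if its automorphisms are dense in its endomorphisms; then all orbits of tuples are preserved by all polymorphisms. It has the \emph{strict order property} if some first-order definable strict partial order on tuples has an infinite chain. It has an $\omega$-categorical Ramsey expansion if and only if its automorphism group has a closed subgroup that is oligomorphic and extremely amenable~\cite{KPT}. Extreme amenability passes to open subgroups and finite products. A continuous action of such a group on a finite set is trivial, because it fixes a linear order.

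The \emph{algebraic product} $\bA_1\boxtimes\dots\boxtimes\bA_n$ has the domain $A_1\times\dots\times A_n$. For each $i$, it has the relations of $\bA_i$ and the equality of $A_i$, applied to the $i$-th coordinates. Its polymorphisms are the tuples $f=(f_1,\dots,f_n)$ of polymorphisms of the factors~\cite[Section~3]{Products}.

The elements of $\LL$ are the leaves of a dense binary tree. We write $xy|z$ for $C$; it says that some node lies above $x$ and $y$ but not above $z$, and $x=y$ is allowed. Every countable binary branching $C$-structure embeds into $\LL$. A non-constant tuple is divided into two parts at its root, and we call this partition its \emph{root split}. For $a\neq b$, the set $\{u\mid ua|b\}$ is a \emph{cone}; it is a copy of $\LL$. A generic linear order $\prec$ in which all cones are convex gives a Ramsey expansion. This order is dense, cones have no endpoints, and all pairs $a\prec b$ lie in one orbit of the expansion.

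All admissible structures are finitely bounded homogeneous model-complete cores with an $\omega$-categorical Ramsey expansion; for the first three see~\cite{Book,BJP,KVP}.

\subsection{Results from the Literature}

An operation $w$ of arity at least two is \emph{cyclic} if $w(x_1,\dots,x_p)=w(x_2,\dots,x_p,x_1)$. An algebra is \emph{trivial} if it has two elements and all its operations are projections.

\begin{theorem}[\cite{Bul,Zhuk}]\label{thm:finite}
The CSP of a finite structure with a cyclic polymorphism is in P.
\end{theorem}

\begin{theorem}[\cite{BK}]\label{thm:cyclic}
Let $\mathbf A$ be a finite idempotent algebra such that no subalgebra has a trivial quotient. Then $\mathbf A$ has a cyclic term operation of every prime arity greater than $|A|$.
\end{theorem}

\begin{theorem}[\cite{BPcan}]\label{thm:canon}
Let $\Gamma$ be an extremely amenable permutation group on $X$, let $\Delta$ be an oligomorphic permutation group on $Y$, and let $f\colon X\to Y$. Then the closure of $\{\beta f\alpha\mid\alpha\in\Gamma,\beta\in\Delta\}$ contains a function that is \emph{canonical}, that is, maps every $\Gamma$-orbit of tuples into a single $\Delta$-orbit.
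\end{theorem}

We need a few properties of the temporal operations. We have $\pp(a,b)\le\pp(a',b')$ if and only if $a\le\min(0,a')$, or $a,a'>0$ and $b\le b'$. The operation $\lele$ is injective and puts the pairs $(a,b)$ with $a\le0$ below the others. It orders the former by $a$ and then $b$, and the latter by $b$ and then $a$. Each of $\min,\mi,\mx,\lele$ attains a least value on $[0,\infty)^2$. This happens exactly when at least one argument is $0$ (for $\min$), when both are $0$ (for $\mi$ and $\lele$), or when exactly one is $0$ (for $\mx$).

Let $\Sigma\subseteq\{0,1\}^r$ be a linear subspace that contains $(1,\dots,1)$. The formula $\phi_\Sigma(z_1,\dots,z_r)$ over $\LL$ says that the tuple is constant or that its root split is given by a vector in $\Sigma$. An \emph{affine Horn clause} is a disjunction of disequalities and at most one formula $\phi_\Sigma$.

\begin{theorem}\label{thm:factors}
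Let $\bD$ be a first-order expansion of $\bA$, with any signature, that has no primitive positive construction of $K_3$.
\begin{enumerate}
\item \emph{(\cite{BKara}; see \cite[Section~4]{Products}.)} Let $\bA=(\Q;<)$. Up to reversing the order, either $\lele\in\Pol(\bD)$, or $\Pol(\bD)$ contains $\pp$ and one of $\min,\mi,\mx$, and all its binary canonical operations are essentially unary. In both cases, every binary canonical polymorphism is strictly increasing in one of its arguments, whatever the values of the other argument.
\item \emph{(\cite{BJP}.)} If $\bA=(\LL;C)$, then every relation of $\bD$ is defined by a conjunction of affine Horn clauses.
\item \emph{(\cite{KVP}.)} If $\bA=(\mathbb P;<,\perp)$, then $\bD$ has a binary polymorphism that induces a semilattice operation on the orbits of pairs.
\end{enumerate}
\end{theorem}

The polymorphism in item~3 is one of the two product embeddings $e_<$ and $e_\le$ from~\cite{KVP}.

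\subsection{Standing Assumptions}

Until Section~\ref{sect:class}, we fix $\bB$ as in Theorem~\ref{thm:main} and assume that it has no primitive positive construction of $K_3$. Put $\cC=\Pol(\bB)$ and $G=\Aut(\bB)=\prod_i\Aut(\bA_i)$. Let $H=\prod_iH_i$, where $H_i\le\Aut(\bA_i)$ is closed, oligomorphic, and extremely amenable; for $\LL$ we take $H_i=\Aut(\LL;C,\prec)$. Fix $k\ge3$ greater than the arities of $\bB$ and the factors, and greater than the sizes of the bounds of the factors. An orbit is a $G$-orbit unless another group is named.

The structure $\bB$ is a model-complete core, and the clone $\cC_i=\{f_i\mid f\in\cC\}$ is closed~\cite[Section~3]{Products}. Hence $\cC_i$ is the polymorphism clone of a first-order expansion of $\bA_i$, and Theorem~\ref{thm:factors} applies to it. We reverse the order in some factors so that item~1 holds as stated.

A \emph{domain} of the $i$-th factor is a non-empty $\cC$-invariant subset of $A_i^k$, or the quotient of such a set by an invariant equivalence relation. From now on, a \emph{relation} on $B$, on $A_i$, or on a domain is always a $\cC$-invariant one. Relations are closed under primitive positive definitions, every orbit is a relation, and there are finitely many relations of each arity. We use two standard facts.

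\begin{description}
\item[(F1)] Consider a family of conditions of the form $f(\xi)\in Z$ on an operation $f\in\cC$ of fixed arity, where $\xi$ is a list of argument tuples and $Z$ is $G$-invariant. If every finite subfamily can be satisfied, then the whole family can be satisfied. This follows from K\H{o}nig's lemma.
\item[(F2)] Let $\cC_d$ consist of the polymorphisms that fix a finite tuple $d$. No quotient of a subalgebra of a finite power of $(B;\cC_d)$ is trivial. Otherwise $\bB$ would have a primitive positive construction of $K_3$~\cite{Birk,wonderland}.
\end{description}

Finally, we fix an odd prime $p$ that is large enough for the proof of Lemma~\ref{lem:phase}. It depends only on $\bB$.

\section{Pseudo-solutions}\label{sect:pseudo}

This section defines the algorithm and the three constructions on which its correctness rests.

\subsection{Sections}

Let $N\ge2$. Consider the variety generated by all algebras with at most $N$ elements and a single cyclic operation $w$ of arity $p$; idempotence is not required. Let $\F_N(X)$ be its free algebra on a finite set $X$. This algebra is finite, $\F_N$ is a functor, and we view $\F_N(X')$ as a subalgebra of $\F_N(X)$ if $X'\subseteq X$. The variety contains the two-element semilattice. So all terms for an element of $\F_N(X)$ use the same generators, which form its \emph{support}.

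A \emph{system of width $\ell$} on a finite set of variables consists of a finite set $\cS(W)$ for every non-empty set $W$ of at most $\ell$ variables, together with compatible restriction maps $\cS(W')\to\cS(W)$ for $W\subseteq W'$. Morphisms are families of maps that commute with restrictions. Subsystems and products are defined componentwise. An \emph{$N$-section} is a family of elements $\zeta_W\in\F_N(\cS(W))$ that is compatible with the restriction maps.

The supports of a section form a subsystem whose restriction maps are surjective, and the section is a section of this subsystem. Morphisms map sections to sections. For $y\in\F_N(X)$ and $y'\in\F_N(X')$, let $y\otimes y'\in\F_N(X\times X')$ be the image of $y$ under the homomorphism that sends a generator $x$ to the image of $y'$ under $x'\mapsto(x,x')$. This construction is natural in $X$ and $X'$. Hence \emph{a finite product of systems with $N$-sections has an $N$-section}. The number of factors has no influence on $\ell$ or $N$, and we will rely on this throughout.

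\subsection{The Algorithm}

A factor is called \emph{splitting} if it is $(\Q;<)$ or $(\LL;C)$. For such a factor, let $T_i(x,y,z)$ say that $x\ne y$ and
\[
z<\min(x,y)\quad\text{(for $\Q$)},\qquad\qquad xy|z\quad\text{(for $\LL$)}.
\]
Take an instance of $\Csp(\bB)$ with variable set $V$. For every splitting factor $i$, all $x,y\in V$, and $0\le j\le|V|$, add a Boolean variable $b^i_{x,y,j}$. These are the \emph{counters}. Add the following constraints, where $T_i$ is applied to the $i$-th coordinates:
\begin{equation}\label{eq:counter}
b^i_{x,y,0}=0,\qquad b^i_{x,y,|V|}=1,\qquad T_i(x,y,z)\wedge b^i_{x,y,j}=1\ \Rightarrow\ b^i_{x,z,j-1}=1\quad(j\ge1).
\end{equation}
Let $V^+$ be the enlarged set of variables. Every solution extends to $V^+$. Indeed, let $\rho(x,y)\in\{1,\dots,|V|\}$ be the position of $\min(x,y)$ among the values of the solution, or the depth of the lowest common ancestor of $x$ and $y$ in the finite tree formed by these values. Set $b^i_{x,y,j}=1$ if and only if $\rho(x,y)\le j$.

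A \emph{local solution} on $W\subseteq V^+$ is an assignment to $W$ that satisfies all constraints whose variables lie in $W$. For an open subgroup $H'\le H$, let $\cT_{H'}(W)$ be the finite set of $H'$-orbits of local solutions on $W$; the group does not act on the counters.

\begin{definition}
A \emph{pseudo-solution over $H'$ of level $(\ell,N)$} is the system of supports of an $N$-section of the system $\cT_{H'}$ of width $\ell$. Its variable set is $V$, or $V^+$ if we call it \emph{ranked}. Its \emph{members} on $W$ are the local solutions whose orbits belong to it. If no group is named, then $H'=H$.
\end{definition}

We always assume $\ell\ge k$. A pseudo-solution gives one of every lower level by restriction. It also gives one over every larger subgroup of $H$, and a ranked one gives one on $V$. Every member extends to every larger set of at most $\ell$ variables.

For a level that depends only on $\bB$, our algorithm accepts if and only if a ranked pseudo-solution of this level exists.

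\begin{lemma}\label{lem:algo}
For every fixed level, one can decide in polynomial time whether a ranked pseudo-solution exists. If the instance has a solution, then one exists.
\end{lemma}

\begin{proof}
A solution gives a section that consists of generators. For the first claim, let $X$ range over the finitely many sets of $H$-orbits of tuples of length at most $\ell$ with a fixed pattern of entries from $B$ and from $\{0,1\}$. Form a finite structure on the disjoint union of the sets $\F_N(X)$ and one further element. Its relations are the sets $\F_N(X')$ for $X'\subseteq X$ and the graphs of the homomorphisms induced by restrictions. It has a cyclic polymorphism: apply $w$ if all arguments lie in the same $\F_N(X)$, and return the further element otherwise. Sections are the solutions of an instance of its CSP with one variable for each $W$. Now apply Theorem~\ref{thm:finite}.
\end{proof}

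\subsection{Three Constructions}

Let $\cS$ be a pseudo-solution and let $\bar x$ be a tuple of at most $\ell$ variables from $V$. The \emph{hull} $K_i(\bar x)$ is the smallest relation on $A_i$ that contains the $i$-th components of all values $s(\bar x)$ of members $s$. The hull of a subtuple is the corresponding projection. We call $\cS$ \emph{exact} in the $i$-th factor if $K_i(\bar x)$ is a single orbit for all $k$-tuples $\bar x$.

A pseudo-solution is \emph{derived} from $\cS$ if, for every $W\subseteq V$, its members on $W$ lie in the smallest relation on $B$ that contains the members of $\cS$ on $W$. Hulls can only shrink when we pass to a derived pseudo-solution. All three constructions below preserve being derived from $\cS$. The levels that they require do not depend on the instance.

\begin{lemma}[Applying a polymorphism]\label{lem:apply}
Let $\cS_1,\dots,\cS_M$ be pseudo-solutions of level $(\ell,N)$ over open subgroups of $H$, and let $f\in\cC$ be $M$-ary. There is a pseudo-solution $f(\cS_1,\dots,\cS_M)$ of the same level such that each of its members on $W$ lies in the orbit of $f(s_1,\dots,s_M)$ for some members $s_j$ of $\cS_j$ on $W$.
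\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:canon} to $f$, to the product of the $M$ subgroups acting on $B^M$, and to $H$. The resulting canonical function is a polymorphism, so it induces a morphism $\cS_1\times\dots\times\cS_M\to\cT_H$. Take the supports of the image of a section.
\end{proof}

\begin{lemma}[Pinning]\label{lem:pin}
For all $m,\ell,N$ there is $N'$ with the following property. Let $\cS$ be a pseudo-solution of level $(\ell+m,N')$, possibly ranked, and let $c$ be a member on a set $W_0$ of size at most $m$. Then there is a pseudo-solution $\cS[c]$ of level $(\ell,N)$ over the stabiliser $H_c$ such that each of its members on $W$ is the restriction of a member of $\cS$ on $W\cup W_0$ that extends $c$.
\end{lemma}

\begin{proof}
Let $\cS'(W)$ consist of the elements of $\cS(W\cup W_0)$ that restrict to the orbit of $c$. Put $Y_W=\F_N(\cS'(W))\cup\{\bot\}$ and define a $p$-ary operation on $Y_W$ as follows. If all arguments are $\bot$, return $\bot$. Otherwise replace every $\bot$ by the nearest cyclically preceding argument that is not $\bot$, and apply $w$. This operation is cyclic, and the restriction maps are homomorphisms. The sizes $|Y_W|$ are bounded in terms of $m,\ell,N$; let $N'$ be such a bound.

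Let $\zeta$ be the section of $\cS$. Consider the homomorphism $\F_{N'}(\cS(W\cup W_0))\to Y_W$ that fixes the generators in $\cS'(W)$ and sends the others to $\bot$. The image of $\zeta_{W\cup W_0}$ is not $\bot$, because $c$ extends to a member on $W\cup W_0$. So these images form an $N$-section of $\cS'$. Every element of $\cS'(W)$ contains an assignment that extends $c$, and this assignment is unique up to $H_c$. Restricting it to $W$ gives a morphism $\cS'\to\cT_{H_c}$.
\end{proof}

\begin{lemma}[Evaluation]\label{lem:eval}
For all $m,\ell,N$ there is $N'$ with the following property. Let $H'\le H$ contain the stabiliser of at most $m$ elements, let $\cS$ be a pseudo-solution over $H'$ of level $(\ell,N')$, and let $f\in\cC$ be $p$-ary. Suppose that for certain $k$-tuples $\bar x$ we are given
\begin{itemize}
\item an $H'$-invariant set $D_{\bar x}\subseteq B^k$ that is closed under $f$ and contains all values of $\bar x$ in $\cS$;
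\item an $H'$-invariant homomorphism $\lambda_{\bar x}$ from $(D_{\bar x};f)$ to an algebra with a cyclic operation $w_{\bar x}$.
\end{itemize}
Then there is a derived pseudo-solution over $H'$ of level $(\ell,N)$ in which each of these tuples $\bar x$ has all its values in one fibre of $\lambda_{\bar x}$. The corresponding value of $\lambda_{\bar x}$ is generated under $w_{\bar x}$ by those that occur in $\cS$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:canon} we may assume that $f$ is canonical with respect to $((H')^p,H')$; the invariance assumptions ensure that the hypotheses survive. Then $f$ induces a morphism $\cT_{H'}^p\to\cT_{H'}$. Let $\cS'$ be the closure of $\cS$ under this morphism. On $Y_W=\F_N(\cS'(W))$, let $\hat f(y_1,\dots,y_p)$ be the image of $y_1\otimes\dots\otimes y_p$ under $\F_N(f)$, and put
\[
w'(y_1,\dots,y_p)=w\bigl(\hat f(y_1,\dots,y_p),\ \hat f(y_2,\dots,y_p,y_1),\ \dots,\ \hat f(y_p,y_1,\dots,y_{p-1})\bigr).
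\]
This operation is cyclic and commutes with restrictions. Let $N'$ bound the sizes $|Y_W|$. The homomorphisms $\F_{N'}(\cS(W))\to(Y_W;w')$ that fix the generators map the section of $\cS$ to an $N$-section of $\cS'$.

Let $W$ be the set of entries of $\bar x$. Suppose that $\lambda_{\bar x}$ has the constant value $a_j$ on the support of $y_j\in Y_W$. Then it has the constant value $w_{\bar x}(a_1,\dots,a_p)$ on the support of $\hat f(y_1,\dots,y_p)$. Since $w_{\bar x}$ is cyclic, the same holds for all rotations, and hence for $w'(y_1,\dots,y_p)$. Generators have singleton supports, so the claim follows by induction on terms.
\end{proof}

\section{Orders and Trees}\label{sect:split}

In this section we make a ranked pseudo-solution exact in all splitting factors. The counters are lost when a polymorphism is applied. We therefore treat every factor separately, starting from the same ranked pseudo-solution, and combine the results afterwards.

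\subsection{Polymorphisms}

Let $i$ be a splitting factor. We call it \emph{injective} if it is $(\LL;C)$ or if $\lele\in\cC_i$. For $\Q$, put $D_0=\{0\}$ and $D_1=(0,\infty)$. For $\LL$, fix $a\prec b$ and put $D_0=\{u\mid ua|b\}$ and $D_1=\{u\mid ub|a\}$. In both cases put $D=D_0\cup D_1$, and let $H^i\le H$ be the subgroup that preserves $D_0$ and $D_1$ in the $i$-th coordinate. Note that
\begin{equation}\label{eq:inside}
\text{if one of $x,y$ lies in $D_0$ and the other in $D_1$, then $T_i(x,y,z)$ holds exactly for $z\notin D$.}
\end{equation}

\begin{lemma}\label{lem:ops}
The clone $\cC_i$ contains operations $m$ and $e$ with the following properties.
\begin{enumerate}
\item $m$ is binary, preserves $D$, and induces a semilattice operation or a group operation on $\{D_0,D_1\}$.
\item $e$ is ternary, and is injective if the factor is injective. Let $Z$ be the disjoint union of finite sets $Z_0$ and $Z_1$, and let $z,y_0,y_1\colon Z\to A_i$ with $z(Z_j)\subseteq D_j$. If the factor is injective, assume that two elements of $Z_j$ with the same value under $y_j$ have the same values under all three maps. Then the orbit of $e(z,y_0,y_1)$ depends only on the orbits of $y_0|_{Z_0}$ and $y_1|_{Z_1}$.
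\end{enumerate}
\end{lemma}

\begin{proof}
For $\Q$, let $m$ be one of $\min,\mi,\mx,\lele$, followed by an automorphism that moves its least value on $[0,\infty)^2$ to $0$. If the factor is not injective, put $e(z,y_0,y_1)=\pp(z,y_1)$. Otherwise put
\[
e(z,y_0,y_1)=\lele\bigl(\gamma(\lele(z,y_0)),y_1\bigr),
\]
where $\gamma$ is a self-embedding of $(\Q;<)$ such that $\gamma(\lele(z,y))$ is negative for $z\le0$ and positive for $z>0$. In both cases $Z_0$ is placed below $Z_1$, and $Z_1$ is ordered by $y_1$. The set $Z_0$ is collapsed in the first case and ordered by $y_0$ in the second.

For $\LL$, let $t_1,\dots,t_r$ be maps from a countable set to $\LL$ that together separate points. Substituting trees into leaves gives an injection $[t_1,\dots,t_r]$ into $\LL$ under which a non-constant tuple has the root split that it has under the first $t_j$ on which it is not constant. Let $\kappa$ send $D$ to $a$ and fix all other points. Put
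\[
m(u,v)=[\kappa(u),\kappa(v),t(u,v),u,v],\qquad
e(z,y_0,y_1)=[\kappa(z),t'(z),y_{j(z)},z,y_0,y_1].
\]
Here $t(u,v)=b$ if one of $u,v$ lies in $D_0$ and the other in $D_1$, and $t(u,v)=a$ otherwise. Further, $(t'(z),j(z))$ is $(b,1)$ for $z\in D_1$ and $(a,0)$ otherwise.

Suppose that all argument tuples satisfy $\phi_\Sigma$. A tuple that is not constant under $\kappa$ keeps its root split. A tuple that is constant under $\kappa$ is constant or lies in $D$, and in the latter case its vector of sides lies in $\Sigma$. As $\Sigma$ is closed under sums, the first non-constant map in either list has its root split in $\Sigma$. So $m$ and $e$ preserve $\phi_\Sigma$. They are injective, and hence preserve all affine Horn clauses. By Theorem~\ref{thm:factors} they lie in $\cC_i$.

After composing $m$ with an automorphism that sends $m(a,a)$ to $a$ and $m(a,b)$ to $b$, it induces addition modulo $2$. The operation $e$ separates $Z_0$ from $Z_1$ at a node and arranges $Z_j$ as $y_j$ does.
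\end{proof}

We say that a binary operation $g\in\cC_i$ \emph{copies} its first argument if $g(s,t)$ lies in the orbit of $s$ for all tuples $s,t$, provided, for an injective factor, that every equality between entries of $s$ also holds in $t$. Copying the second argument is defined in the same way.

\begin{lemma}\label{lem:copy}
A binary operation $g\in\cC_i$ that is canonical with respect to $(H_i^2,H_i)$ copies one of its arguments.
\end{lemma}

\begin{proof}
For $\Q$ this follows from Theorem~\ref{thm:factors}. For $\LL$, the operation $g$ preserves $\neq$. For $x\prec x'$, the $\prec$-comparison of $g(x,y)$ and $g(x',y')$ depends only on that of $y$ and $y'$. After exchanging the arguments if necessary, the outcomes for $y\prec y'$ and $y\succ y'$ agree. By density the outcome for $y=y'$ is the same. So $g$ is strictly monotone in its first argument, whatever the values of the second.

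Let $xx'|x''$ and let $y,y',y''$ be arbitrary. Choose $x_-$ below and $x_+$ above both $x$ and $x'$ with $x_-x_+|x''$, and choose $v\ne y''$. Then $g(x_-,v)\,g(x_+,v)\,|\,g(x'',y'')$. The points $g(x,y)$ and $g(x',y')$ lie between $g(x_-,v)$ and $g(x_+,v)$. Cones are convex, so $g(x,y)\,g(x',y')\,|\,g(x'',y'')$. Thus $g$ copies its first argument.
\end{proof}

\subsection{Exactness}

Fix a ranked pseudo-solution $\cS$. Two variables are \emph{tied} in the $i$-th factor if they have the same $i$-th coordinate in all members of $\cS$. They then have the same $i$-th coordinate in every derived pseudo-solution. A derived pseudo-solution is \emph{good for $i$ on $U\subseteq V$} if two conditions hold. First, the hull $K_i(\bar x)$ of every $k$-tuple from $U$ is a single orbit. Second, if the factor is injective, then variables from $U$ that are not tied have different $i$-th coordinates.

\begin{lemma}\label{lem:one}
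For every level $(\ell,N)$, if the level of $\cS$ is high enough, then for every splitting factor $i$ and every $U\subseteq V$ there is a derived pseudo-solution of level $(\ell,N)$ that is good for $i$ on $U$.
\end{lemma}

\begin{proof}
We use induction on $|U|$. If all variables in $U$ are tied, then $\cS$ itself is good. Otherwise, let $j$ be least such that, for some $x,y\in U$, there is a member $c$ on $\{x,y,b^i_{x,y,j}\}$ in which $x$ and $y$ have different $i$-th coordinates and $b^i_{x,y,j}=1$. By~\eqref{eq:counter}, such a $j$ exists and $j\ge1$. After moving $c$ by an element of $H$, one of these two coordinates lies in $D_0$ and the other in $D_1$. Then $H_c\le H^i$.

We claim that every $z\in U$ has its $i$-th coordinate in $D$ in all members of $\cS[c]$. If not, then by~\eqref{eq:inside} some member of $\cS$ extends $c$ and satisfies $T_i(x,y,z)$. Extend it to $b^i_{x,z,j-1}$. This counter has the value $1$ by~\eqref{eq:counter}, and $x$ and $z$ have different $i$-th coordinates. This contradicts the choice of $j$.

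View $\cS[c]$ as a pseudo-solution over $H^i$. Let $f\in\cC$ be such that $f_i$ is the $p$-ary iterate of $m$. As $p$ is odd, $f_i$ induces an idempotent cyclic operation on $\{D_0,D_1\}$. Apply Lemma~\ref{lem:eval} to the tuples $(z,\dots,z)$ with $z\in U$, where $\lambda$ records the part of $D$. We obtain a derived pseudo-solution $\cS'$ over $H^i$ of level $(\ell,N)$, and a partition $U=U_0\cup U_1$ such that the variables in $U_0$ always have their $i$-th coordinate in $D_0$ and those in $U_1$ in $D_1$. Both parts are non-empty, because $x$ and $y$ keep their sides.

By induction there are $\cS_0$ and $\cS_1$ of level $(\ell,N)$ that are good for $i$ on $U_0$ and $U_1$, respectively. Let $\hat e\in\cC$ have $i$-th component $e$. By Lemmas~\ref{lem:apply} and~\ref{lem:ops}, $\hat e(\cS',\cS_0,\cS_1)$ is good for $i$ on $U$. Pinning and evaluation were each applied once, starting from $\cS$ itself, and Lemma~\ref{lem:apply} keeps the level. So the level required of $\cS$ does not depend on $U$.
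\end{proof}

\begin{proposition}\label{prop:split}
For every level $(\ell,N)$, a ranked pseudo-solution of sufficiently high level has a derived pseudo-solution of level $(\ell,N)$ that is exact in all splitting factors.
\end{proposition}

\begin{proof}
Suppose that $\cS_J$ is good on $V$ for all factors in a set $J$ of splitting factors, and that $\cS_i$ is good on $V$ for another splitting factor $i$. We construct a pseudo-solution of the same level that is good for $J\cup\{i\}$. With Lemma~\ref{lem:one}, this proves the proposition.

Choose a binary $f\in\cC$ whose $i$-th component is $\lele$ (for an injective order), $\pp$ (for any other order), or $(x,y)\mapsto e(x,x,y)$ (for a tree). Let $\iota_0$ and $\iota_1$ be endomorphisms of $\bB$ that act as the identity outside the $i$-th factor. In the $i$-th factor they map into the negative and the positive numbers, respectively, or into the cones $D_0$ and $D_1$. Put $g_l(x,y)=f(\iota_l(x),y)$. In the $i$-th factor, $g_0$ copies its first argument and $g_1$ copies its second.

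This remains true if we replace $f$ by a function that is canonical with respect to $(H^i\times H,H)$, using Theorem~\ref{thm:canon}. By Lemma~\ref{lem:copy}, in every factor from $J$ the operations $g_0$ and $g_1$ then copy one and the same argument. Consider
\[
g_1\bigl(\cS_J,\ g_0(\cS_i,\cS_J)\bigr).
\]
In the $i$-th factor it has the orbits of $\cS_i$. In a factor from $J$ it has the orbits of $\cS_J$, whichever argument is copied there. The proviso about equalities is satisfied, since in an injective factor a good pseudo-solution has equalities only between tied variables.
\end{proof}

\section{Factors without the Strict Order Property}\label{sect:nsop}

This section is purely algebraic. Its goal is Proposition~\ref{prop:indep}, which says that in a suitable domain two coordinates of a relation can only influence each other if they determine each other up to finitely many choices.

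\subsection{Shadows and Absorption}

The orbits in a domain $Q$ are called its \emph{labels}, and its non-empty unary relations are its \emph{subdomains}. We identify a set of labels with its union. The \emph{shadow} of a relation $R\subseteq Q^r$ is the set of tuples of labels of its members. A shadow is \emph{full} if it contains all tuples of labels. A relation is \emph{subdirect} if it projects onto $Q$ in every coordinate. Binary relations are composed from left to right.

If the incidence graph of a primitive positive formula is a forest, then the shadow of the relation that it defines is given by the same formula over the shadows. This holds because $G$ is transitive on each label. We call this the \emph{tree rule}.

A subdomain $U\subseteq Q$ \emph{absorbs} $Q$ by $f\in\cC$, of arity at least two, if $f$ returns an element of $U$ whenever at most one argument lies outside $U$. A relation $E\subseteq Q^r$ is \emph{$U$-essential} if it is disjoint from $U^r$, but for every coordinate it has a tuple that lies in $U$ at all other coordinates. The next lemma is standard for finite algebras~\cite{BK,BKazda}.

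\begin{lemma}\label{lem:abs}
\begin{enumerate}
\item If $U$ does not absorb $Q$, then there are $U$-essential relations of all arities $r\ge2$.
\item If $U$ absorbs each of finitely many domains, then it absorbs all of them by one operation.
\item Let $U_1,\dots,U_r$ absorb $Q$ by the same $h$-ary operation, and let $R\subseteq Q^r$ be a non-empty relation. Suppose that for any $h-1$ or fewer coordinates $j$, some tuple of $R$ lies in $U_j$ at all of them. Then $R$ meets $U_1\times\dots\times U_r$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. By (F1) there are finitely many argument lists of length $r$, each with at most one entry outside $U$, that no polymorphism maps into $U$ simultaneously. The tuples of values of all $r$-ary polymorphisms on these lists form a relation $E$. It has no tuple inside $U$, and its coordinates are divided into $r$ blocks such that, for each block, some tuple lies in $U$ outside that block. Take a relation with these properties and with the fewest coordinates. No block is empty. Suppose that a block contains $j$ and further coordinates. By minimality, the projection that forgets $j$ has a tuple inside $U$. So $E$ has a tuple that lies in $U$ outside $j$. Restrict the other coordinates of the block to $U$ and project them away. This gives a smaller relation with the same properties, a contradiction.

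2. If $f$ works for one domain and $g$ for another, then $f(g(\dots),\dots,g(\dots))$, with disjoint variables, works for both.

3. Use induction on the number of coordinates that are required to lie in their sets $U_j$. Given at least $h$ of them, take $h$ tuples that each miss a different requirement, and apply the operation.
\end{proof}

For the rest of this section, all domains belong to a factor without the strict order property. We use this assumption in the following form:
\begin{equation}\label{eq:nsop}
\text{a $G$-invariant preorder on a domain is symmetric on every label.}
\end{equation}
Indeed, if $x$ were strictly below $\alpha x$ for some $\alpha\in G$, then $x,\alpha x,\alpha^2x,\dots$ would be an infinite chain. Suppose that a binary relation $\lambda$ relates two elements with the same label. Applying~\eqref{eq:nsop} to its reflexive transitive closure shows that all elements with this label lie on $\lambda$-cycles. Hence some power of $\lambda$ is reflexive on all such labels.

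\subsection{Boolean Clauses}

The following lemma excludes shadows that look like the clauses $x\vee y\vee z$ and $\neg x\vee\neg y$. The obvious reduction from satisfiability need not work, because a cycle of such constraints may return to a different element of the same label. Most of the proof deals with this twisting.

\begin{lemma}\label{lem:bool}
Let a domain $P$ be the disjoint union of subdomains $P_0$ and $P_1$. There are no relations $O_3\subseteq P^3$ and $X\subseteq P^2$ whose shadows consist exactly of the tuples of labels that are not inside $P_0^3$ and not inside $P_1^2$, respectively.
\end{lemma}

\begin{proof}
Suppose that they exist. We call $P_0$ and $P_1$ the \emph{sides}. Let $O_{12},O_{13},O_{23}$ arise from $O_3$ by restricting the remaining coordinate to $P_0$ and projecting it away. Below, $O$ denotes any of these three relations. Its shadow consists of the pairs of labels that are not inside $P_0^2$.

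\smallskip\noindent\emph{Step 1: a partial order.}
A \emph{link} is a binary relation on $P$ that is disjoint from $P_1\times P_0$. It is \emph{complete} if its shadow contains all other pairs of labels. By the tree rule, $X\circ O$ and $(O\circ X)^{-1}$ are complete links, and so are their powers. By~\eqref{eq:nsop}, every complete link has a reflexive power.

Reflexive links are closed under composition, so there is a largest one, which we denote by $\le$. It is a preorder and a complete link. Let $x\le y$ lie on the same side. Then $y\le x'$ for some $x'$ with the label of $x$, and $x'\le x$ by~\eqref{eq:nsop}. So $\le$ is symmetric on each side. We replace $P$ by its quotient modulo ${\le}\cap{\ge}$. The assumptions persist, and $\le$ is still the largest reflexive link. It is now equality on each side, and therefore each side is a single label.

\smallskip\noindent\emph{Step 2: permutations.}
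The restriction of a complete link to a side is total and surjective, and it has a power that is the identity. So it is a permutation. Applying this to $X\circ O$ and $O\circ X$, we see that $O$ and $X$ restrict to bijections from $P_0$ to $P_1$ and from $P_1$ to $P_0$. Let $\nu_O$ and $\nu_X$ be the resulting permutations of $P$. They commute with $G$, and the permutations that commute with $G$ form a finite group.

We claim that $\nu_O$ commutes with every $f\in\cC$. Let $\xi_0$ be a list of arguments, and obtain $\x_1,\x_2,\dots$ by applying $\nu_O$ and $\nu_X$ alternately. This sequence is periodic. If $f(\xi_j)\in P_{b_j}$, then $b_{2j}+b_{2j+1}\ge1\ge b_{2j+1}+b_{2j+2}$. By periodicity all these inequalities are equalities. So the pair $(f(\xi_0),f(\xi_1))\in O$ has its entries on different sides, which proves the claim.

Write $\nu_{jl}$ for the permutation that belongs to $O_{jl}$. Put $\sigma=\nu_{13}^{-1}\nu_{23}\nu_{12}$, where maps are composed as usual, and
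\[
R=\{(x,\nu_{12}^{-1}y,\nu_{13}^{-1}z)\mid(x,y,z)\in O_3\}.
\]
Then $R$ is a relation, and $\sigma$ exchanges the sides and commutes with $\cC$. All cycles of $\sigma$ have the same finite length. By considering the tuples of $O_3$ with at most one entry in $P_1$, we find that
\begin{equation}\label{eq:R}
\begin{aligned}
R\cap(P_0\times P_1\times P_1)&=\emptyset, &
R\cap(P_1\times P_1\times P_1)&=\{(x,x,x)\mid x\in P_1\},\\
R\cap(P_0\times P_0\times P_1)&=\{(y,y,\sigma y)\mid y\in P_0\},\quad &
R\cap(P_0\times P_1\times P_0)&=\{(y,\sigma^{-1}y,y)\mid y\in P_0\}.
\end{aligned}
\end{equation}
Moreover, $\{(\sigma y,\sigma x)\mid x\le y\}$ is a reflexive link, so $\sigma$ reverses $\le$.

\smallskip\noindent\emph{Step 3: binary polymorphisms.}
Let $g\in\cC$ be binary, $x\in P_1$, and $y\in P_0$. Apply $g$ to $(x,x,x)$ together with $(y,y,\sigma y)$, and together with $(y,\sigma^{-1}y,y)$. By~\eqref{eq:R}, $g(x,\sigma^{\pm1}y)$ equals $g(x,y)$ if $g(x,y)\in P_1$, and equals $\sigma^{\pm1}g(x,y)$ otherwise. As $g$ commutes with $\sigma$, it follows that for all $x,y\in P$
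\[
g(x,\sigma y)\in\{g(x,y),\ \sigma g(x,y)\}.
\]
When $y$ runs once around its cycle, the value returns to its starting point. All cycles have the same length, so either every step moves the value or none does. Thus one of the following holds throughout $\langle\sigma\rangle x\times\langle\sigma\rangle y$:
\[
g(\sigma x,y)=\sigma g(x,y)\ \text{ and }\ g(x,\sigma y)=g(x,y),\qquad\text{or}\qquad
g(\sigma x,y)=g(x,y)\ \text{ and }\ g(x,\sigma y)=\sigma g(x,y).
\]
We say that $g$ \emph{tracks} its first or its second argument at $(x,y)$, respectively. The value lies on the side of the tracked argument, since the other argument can be moved to that side.

\smallskip\noindent\emph{Step 4: edges.}
Since $\le$ is complete, there are $v\in P_0$ and $u\in P_1$ with $v\le u$. If $v\le\sigma v$, we choose $u=\sigma v$. Call the pairs in the orbit of $(v,u)$ \emph{edges}. We claim that the tracked argument does not change when one argument is replaced by the other end of an edge. This is clear if $u=\sigma v$. Otherwise no $z\in P_0$ satisfies $z\le\sigma z$. By symmetry it suffices to compare $(v,y)$ with $(u,y)$ for $y\in P_0$. Put $z=g(v,y)\in P_0$, and recall that $\sigma u\le\sigma v$.

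Suppose that $g$ tracks the first argument at $(v,y)$ and the second at $(u,y)$. Then $z\le g(u,y)\in P_0$, so $z=g(u,y)=g(\sigma u,y)\le g(\sigma v,y)=\sigma z$, which is impossible. In the opposite case, $g(\sigma u,y)\in P_0$ is below $g(\sigma v,y)=z$, and hence equal to it. So $z\le g(u,y)=\sigma^{-1}z$. Applying $\sigma$ gives $z\le\sigma z$ again. This proves the claim.

\smallskip\noindent\emph{Step 5: the contradiction.}
Consider the polymorphisms that fix representatives of $v$ and $u$. They preserve $\le$, and hence the set $\{v,u\}$. By (F2) they are not all projections on this set. By Post's classification~\cite{Post}, one of them is a binary minimum, a binary maximum, or a majority operation on it. A minimum or maximum would track different arguments at $(u,v)$ and $(v,u)$, contrary to Step~4. So let $f$ be a majority operation on $\{v,u\}$.

By Step~4, $f(x,y,y)$ tracks $y$ and $f(x,x,y)$ tracks $x$ at $(v,v)$. Hence $f(\sigma v,v,v)\in P_0$ and $f(\sigma v,\sigma v,v)\in P_1$. Applying $f$ to the tuples $(\sigma v,\sigma v,\sigma v)$, $(v,v,\sigma v)$, and $(v,\sigma^{-1}v,v)$ of $R$, we get from~\eqref{eq:R} that
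\[
f(\sigma v,v,\sigma^{-1}v)\in P_0.
\]
Choose $\alpha\in G$ with $\alpha v=\sigma^2v$. The last display says that $h(x,y)=f(\alpha x,y,x)$ tracks $y$ at $(\sigma^{-1}v,v)$. So $h$ tracks $y$ at $(u,\alpha v)$, that is, $f(\alpha u,\alpha v,u)\in P_0$.

The same argument, for $f$ with its first two arguments exchanged, shows that $h'(x,y)=f(y,\alpha x,x)$ tracks $y$ at $(v,\alpha v)$. Since $(\alpha v,\alpha u)$ is an edge, it tracks $y$ at $(v,\alpha u)$, that is, $f(\alpha u,\alpha v,v)\in P_1$. But $v\le u$ implies $f(\alpha u,\alpha v,v)\le f(\alpha u,\alpha v,u)$, and $\le$ is disjoint from $P_1\times P_0$.
\end{proof}

\subsection{An Absorption Theorem for Orbits}

A domain is \emph{absorption-free} if no proper subdomain absorbs it.

\begin{proposition}\label{prop:absorption}
Let $Q$ be absorption-free, and let $R\subseteq Q^2$ be subdirect. If the shadow of $R$ is connected as a bipartite graph, then it is full.
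\end{proposition}

\begin{proof}
Suppose that the shadow is not full. Let $\Lambda$ be the set of labels. All definitions in Steps~1 and~2 are covered by the tree rule.

\smallskip\noindent\emph{Step 1: a centre.}
The \emph{centre} of a binary relation is the set of labels on the left that are adjacent to all labels. We construct a subdirect $S$ whose centre $C$ is neither empty nor $\Lambda$.

First we find a subdirect $S_0$ with a non-full shadow in which any two labels on the left have a common neighbour. If $R$ does not have this property, take the last of the relations $(R\circ R^{-1})^{2^j}$ whose shadow is not full. If all labels have a common $S_0$-neighbour, put $S=S_0^{-1}$. Otherwise let $a_1,\dots,a_r$ be a smallest set of labels without a common neighbour, so $r\ge3$. Let $S(x,y)$ say that $x$, $y$, and some elements of $a_3,\dots,a_r$ have a common $S_0$-neighbour. Then $S$ is symmetric, $a_3$ is in its centre, and $a_1$ is not adjacent to $a_2$.

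\smallskip\noindent\emph{Step 2: a ternary clause.}
For a label $a$, let $a^+$ be the set of its $S$-neighbours; this is a subdomain. For $Z\subseteq\Lambda$, let $Q_Z$ be the subdomain that consists of the labels $a$ with $a^+\supseteq Z$. Then $Q_\emptyset=Q$ and $Q_\Lambda=C$. Choose a maximal $U\subseteq\Lambda$ such that $C$ does not absorb $Q_U$; clearly $U\ne\Lambda$. Let $Q'$ be the union of the $Q_Z$ with $Z\supsetneq U$. By Lemma~\ref{lem:abs}, $C$ absorbs all these $Q_Z$ by one operation $f$, of arity $h$ say, and there is a $C$-essential relation on $Q_U$ of arity $3h$.

Divide its coordinates into $h$ triples. Suppose that, for every triple, some tuple lies in $Q'$ on this triple and in $C$ elsewhere. Applying $f$ to these $h$ tuples would give a tuple in $C^{3h}$. So there is a triple without such a tuple. Restricting the other coordinates to $C$ and projecting them away gives a $C$-essential relation $E\subseteq Q_U^3$ that is disjoint from $(Q')^3$.

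Every tuple of $E$ has an entry whose label $a$ satisfies $a^+=U$. In particular, $U$ is a proper subdomain. Let $O_3(y_1,y_2,y_3)$ say that $S(x_j,y_j)$ for $j=1,2,3$ and some $(x_1,x_2,x_3)\in E$. Every tuple of $O_3$ has an entry in $U$. Conversely, as $E$ is $C$-essential, every triple of labels with an entry in $U$ lies in the shadow of $O_3$. Restricting the third coordinate to a label outside $U$ gives a binary relation $O$ whose shadow consists of the pairs with an entry in $U$.

\smallskip\noindent\emph{Step 3: a negative clause.}
As $U$ does not absorb $Q$, there is a binary $U$-essential relation $X_0$. Put
\[
P_1=\{x\in U\mid\exists y\ X_0(x,y)\},\qquad P_0=\{x\mid\exists y\in U\ X_0(x,y)\}.
\]
These are subdomains, and $P_0\cap U=\emptyset$. In the shadow of $\rho=X_0\circ O$, a label in $P_0$ points to all labels. Every other label with an $X_0$-neighbour points exactly to the labels in $U$. So the labels on closed walks are those in $P=P_0\cup P_1$, and each of them has a loop. By~\eqref{eq:nsop}, $P=\{x\mid\rho^r(x,x)\}$ for a suitable $r$. Hence $P$ is a subdomain.

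By the tree rule, the restriction of $X_0\circ O\circ X_0^{-1}$ to $P$ has as its shadow the pairs of labels that are not inside $P_1^2$. Together with $O_3\cap P^3$, this contradicts Lemma~\ref{lem:bool}.
\end{proof}

A domain is \emph{reduced} if it has at least two labels, while its quotient by any invariant equivalence relation other than equality has one label. Every domain with at least two labels has a reduced quotient. A \emph{finite correspondence} on $Q$ is a subdirect binary relation in which every element has finitely many neighbours, on either side.

\begin{proposition}\label{prop:indep}
Let $Q$ be reduced and absorption-free, and let $R\subseteq Q^r$ be subdirect. Partition the coordinates so that no projection onto two coordinates from different parts is a finite correspondence. Then the shadow of $R$ is the product of the shadows of its projections onto the parts.
\end{proposition}

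\begin{proof}
We first show that a subdirect binary relation $S$ either has a full shadow or is a bijection. If its shadow is not full, then it is disconnected by Proposition~\ref{prop:absorption}. The transitive closure of $S\circ S^{-1}$ is then an invariant equivalence relation whose quotient has at least two labels. So it is equality, and the same holds for $S^{-1}\circ S$.

Call a relation of arity at least two a \emph{circuit} if its shadow is not full but all its proper projections have full shadows. Restricting all but two coordinates of a circuit to labels gives a subdirect binary relation, which we call a \emph{slice}. Fixing the labels of all but one coordinate leaves a set of labels, which we call a \emph{line}. By the previous paragraph, the lines in a slice are either all full or all singletons. Any two lines are joined by a chain of slices, so all lines of a circuit are singletons and all slices are bijections. Thus, in a circuit, the label of each coordinate is determined by the other labels, and each binary projection is a finite correspondence.

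Now let $J$ be a maximal set of coordinates on which $R$ has a full shadow. For $j\notin J$, some subset of $J\cup\{j\}$ that contains $j$ carries a circuit, and this subset lies in one part. So the labels on $J$ can be chosen freely, and every other label is a function of the labels on $J$ in its own part. The claim follows.
\end{proof}

\section{Shrinking the Hulls}\label{sect:reduce}

We now treat the factors that are not splitting. In one step we remove a given domain from the hulls of all tuples at once. The number of steps is therefore independent of the instance.

\begin{lemma}\label{lem:phase}
Suppose that the $i$-th factor is not splitting, and let $K\subseteq A_i^k$ be a domain with at least two labels. For every level $(\ell,N)$, a pseudo-solution $\cS$ of sufficiently high level has a derived pseudo-solution of level $(\ell,N)$ in which every $k$-tuple whose hull in $\cS$ is $K$ has a strictly smaller hull.
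\end{lemma}

\begin{proof}
Let $\cX$ be the set of these $k$-tuples. Until the end of the proof, hulls refer to $\cS$. We will choose proper subdomains $U_{\bar x}\subsetneq K$ for $\bar x\in\cX$, a constant $m$, and a list $\cS_1,\dots,\cS_M$ of derived pseudo-solutions of level $(\ell,N)$. For every set $W_0\subseteq V$ of size at most $m$, the list contains $\cS[c]$ for one member $c$ from each $H$-orbit in $\cS(W_0)$.

An \emph{input with tag $\bar x\in\cX$} is a list $\xi=(s_1(\bar x),\dots,s_M(\bar x))$, where $s_j$ is a member of $\cS_j$. By Lemma~\ref{lem:apply}, it suffices to find $f\in\cC$ such that $f_i(\xi)\in U_{\bar x}$ for all inputs $\xi$ with tag $\bar x$. By (F1), it suffices to consider finitely many inputs $\xi_1,\dots,\xi_r$, with tags $\bar x_1,\dots,\bar x_r$. Consider the relation
\[
R=\{(f_i(\xi_1),\dots,f_i(\xi_r))\mid f\in\cC\text{ of arity }M\}\subseteq K^r.
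\]
We must show that $R$ meets $U_{\bar x_1}\times\dots\times U_{\bar x_r}$. We have the following.
\begin{quote}
$(*)$\quad The projection of $R$ onto coordinates $j_1,\dots,j_t$ with $tk\le m$ contains the hull $K_i(\bar x_{j_1},\dots,\bar x_{j_t})$.
\end{quote}
To see this, let $W_0$ be the set of variables in these tags and let $\cS[c]$ be in the list, with $c$ a member on $W_0$. All its members give these variables the values $c$. So the projection operation onto this argument shows that the tuple given by $c$ lies in the projection of $R$. These tuples generate the hull.

\smallskip\noindent\emph{Case 1: a proper subdomain $U$ absorbs $K$,} by an operation $g$ of arity $h$. We may assume $h\ge3$, and we put $m=h^2k$. Call a set of tags \emph{compatible} if their joint hull contains a tuple that lies in $U_{\bar x}$ at each of these tags. We choose the sets $U_{\bar x}$ one at a time so that each absorbs $K$ by $g$ and any $h-1$ or fewer tags are compatible. By Lemma~\ref{lem:abs}(3), larger sets of tags are then compatible as well, as long as their hull is defined.

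Let $\bar y$ be the next tag. For a set $I$ of at most $h-2$ earlier tags, let $Z_I\subseteq K$ consist of the values of $\bar y$ that extend to a tuple in the joint hull of $I$ and $\bar y$ that lies in $U_{\bar x}$ for all $\bar x\in I$. This is a subdomain, and it absorbs $K$ by $g$. Any $h-1$ of the sets $Z_I$ intersect, since the tags involved are compatible. Lemma~\ref{lem:abs}(3), applied to the diagonal, shows that the intersection $Z$ of all $Z_I$ is non-empty. Put $U_{\bar y}=Z$ if $Z\ne K$, and $U_{\bar y}=U$ otherwise. Both requirements continue to hold. Now $(*)$ and Lemma~\ref{lem:abs}(3) show that $R$ meets the required product.

This case covers the random partial order. By Theorem~\ref{thm:factors}, a polymorphism induces a semilattice operation on the orbits of pairs, and hence on the labels of $K$. The product of all these labels absorbs $K$.

\smallskip\noindent\emph{Case 2: $K$ is absorption-free.} Then the factor does not have the strict order property. Let $Q$ be a reduced quotient of $K$; it is absorption-free as well. Put $m=2k$. Write $\bar x\equiv\bar y$ if the image of $K_i(\bar x,\bar y)$ in $Q^2$ is a finite correspondence. This is an equivalence relation on $\cX$; transitivity follows by considering the hull of three tags.

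Let $\mathcal E$ be an equivalence class. Choose $\bar x\in\mathcal E$ and a member $c$ on its variables, and let $q\in Q$ be the image of $c(\bar x)$. In $\cS[c]$, the image in $Q$ of every value of $\bar y\in\mathcal E$ lies in a set of the form $\Phi=\{q'\mid(q,q')\in S\}$, where $S$ is a finite correspondence that depends on $\bar y$. There are finitely many such sets. Each is finite and preserved by $\cC_c$, and $H_c$ fixes it pointwise by extreme amenability.

Let $d$ consist of $c$ and of representatives of all elements of these sets. Their product is a finite idempotent algebra under $\cC_d$, whose size is bounded in terms of $\bB$ alone. We choose the prime $p$ to be greater than this bound. By (F2) and Theorem~\ref{thm:cyclic}, some $p$-ary $f\in\cC_d$ is cyclic on each of the sets $\Phi$.

Apply Lemma~\ref{lem:eval} to $\cS[c]$ and $f$, with $\lambda_{\bar y}$ the map to $\Phi$ for $\bar y\in\mathcal E$. This gives a derived pseudo-solution $\cS_{\mathcal E}$ of level $(\ell,N)$ in which every $\bar y\in\mathcal E$ has only one image in $Q$. Let $U_{\bar y}$ be the preimage in $K$ of the label of this image. It is a proper subdomain, since $Q$ has at least two labels. Add $\cS_{\mathcal E}$ to the list, for every class $\mathcal E$.

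Partition the coordinates of $R$ according to the classes of their tags. By $(*)$, the image of $R$ in $Q^r$ is subdirect, and no projection onto coordinates from different parts is a finite correspondence. On the part that belongs to $\mathcal E$, the projection operation onto the argument $\cS_{\mathcal E}$ produces the required labels. By Proposition~\ref{prop:indep}, some tuple of $R$ has the required labels on all parts.

\smallskip
In both cases, each entry of the list comes from $\cS$ by at most one pinning and one evaluation. So the required level does not depend on the instance.
\end{proof}

\begin{proposition}\label{prop:tame}
For every level $(\ell,N)$, a pseudo-solution of sufficiently high level has a derived pseudo-solution of level $(\ell,N)$ that is exact in all factors that are not splitting.
\end{proposition}

\begin{proof}
For each such factor, list the finitely many domains $K\subseteq A_i^k$ with at least two labels, in order of decreasing number of labels. Apply Lemma~\ref{lem:phase} to them in turn; the levels are chosen backwards from $(\ell,N)$. Hulls only shrink, so a domain that has been treated does not return as a hull.
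\end{proof}

\section{Classification and Applications}\label{sect:class}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The product of the factors is finitely bounded and homogeneous, so $\Csp(\bB)$ is in NP. It is NP-hard if $\bB$ has a primitive positive construction of $K_3$~\cite{wonderland}. Suppose that it has none.

Choose a level that suffices to apply first Proposition~\ref{prop:split} and then Proposition~\ref{prop:tame}, and to end at level $(k,2)$. By Lemma~\ref{lem:algo}, it remains to show that an instance with a ranked pseudo-solution of this level has a solution. The two propositions give a pseudo-solution $\cS$ that is exact in all factors.

Fix $i$. The orbits $K_i(\bar x)$ agree on common variables. As $k\ge3$, they define an equivalence relation on $V$, namely equality in the $i$-th coordinate. As $k$ exceeds the arities of $\bA_i$, they define a structure on the equivalence classes. Each of its substructures with at most $k$ elements embeds into $\bA_i$. So it contains no bound, and it embeds into $\bA_i$. By homogeneity, the resulting map $s_i\colon V\to A_i$ sends every $k$-tuple $\bar x$ into $K_i(\bar x)$.

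Since $G$ is the product of the groups $\Aut(\bA_i)$, the map $s=(s_1,\dots,s_n)$ agrees with a local solution on every set of at most $k$ variables, up to an automorphism of $\bB$. Hence $s$ is a solution.
\end{proof}

The first consequence answers the question of~\cite[Section~7]{Products} about partially ordered time, and also gives the corresponding result for phylogenies.

\begin{corollary}
For all $r,s,t$, not all zero, every finite-signature first-order expansion of
\[
(\mathbb P;<,\perp)^{(r)}\boxtimes(\LL;C)^{(s)}\boxtimes(\Q;<)^{(t)}
\]
has a CSP that is in P or NP-complete. Here the exponents denote algebraic powers.
\end{corollary}

Factors of the fourth kind are plentiful. A finitely bounded homogeneous structure becomes a model-complete core when we add $\ne$ and the complements of its relations. It does not have the strict order property if partial isomorphisms of its finite substructures extend to automorphisms of larger finite substructures. Indeed, such an automorphism would close a definable chain into a cycle. By~\cite{HN,HKN}, this covers all finitely bounded free amalgamation classes and the metric spaces with distances in $\{1,\dots,d\}$. The generic $\Lambda$-ultrametric spaces over finite distributive lattices are stable and have Ramsey expansions~\cite{Bra}, so they are covered too.

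Let $(\mathbb I;\mathsf m)$ be the structure of rational intervals with Allen's relation `meets'.

\begin{corollary}
Theorem~\ref{thm:main} remains true if $(\mathbb I;\mathsf m)$ is also allowed as a factor.
\end{corollary}

\begin{proof}
This structure is primitively positively bi-interpretable with $(\Q;<)$~\cite[Section~5]{Products}. By~\cite{Birk}, two $\omega$-categorical structures without constant endomorphisms are bi-interpretable in this sense if and only if their polymorphism clones are topologically isomorphic. So replacing the factor by $(\Q;<)$ gives a bi-interpretable product. By the transfer theorem in~\cite[Section~5]{Products}, every first-order expansion of the one product is mutually primitively positively interpretable with a first-order expansion of the other.
\end{proof}

For example, the dichotomy holds for variables that carry a box in $\Q^d$, a leaf of a phylogeny, a point of a metric space with bounded integer distances, and a value from a finite set, with arbitrary first-order constraints between these attributes in addition to the basic relations.

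\section{Conclusions and Open Problems}\label{sect:conc}

We have proved the tractability conjecture for the first-order expansions of all algebraic products of admissible structures. In every tractable case, the problem reduces in polynomial time to a finite-domain CSP with a cyclic polymorphism. Three gaps separate this result from the full conjecture.

The first concerns general definable orders. Sections~\ref{sect:nsop} and~\ref{sect:reduce} use the absence of the strict order property only through~\eqref{eq:nsop}. Without it, the clauses of Lemma~\ref{lem:bool} do occur in tractable templates: take $x_1<y_1\vee x_2<y_2\vee x_3<y_3$ on the edges of a triangle in $(\Q;<)$. Section~\ref{sect:split} replaces the lemma by a recursion on least elements or roots. Can such a recursion be derived whenever the clauses occur? A natural test is the algebraic powers of branching time, which were also proposed in~\cite{Products}.

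The second concerns first-order reducts. The last step of our proof needs a model-complete core whose orbits on tuples of bounded length can be glued to a solution. We do not know how to complete it when the core is only a reduct of a finitely bounded homogeneous structure.

The third is the Ramsey assumption. We use it to apply polymorphisms to pseudo-solutions, and it would be interesting to do without it.

\end{document}
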